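\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ov}{\overline}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\ba}{\mathbf{a}}

\title[$\cZ$-Stability of Actions of Amenable Tensor Categories]{Jiang-Su Stability of Actions of Amenable Tensor Categories and of Compact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of an amenable unitary tensor category on a simple separable unital nuclear $\cZ$-stable C*-algebra is equivariantly $\cZ$-stable. No outerness or Rokhlin property is assumed, and the tracial state space is arbitrary. We deduce that a simple crossed product of a separable unital nuclear C*-algebra by a compact group is pure if and only if the action absorbs the trivial action on $\cZ$. In that case the algebra itself, and its crossed products by all closed subgroups, are $\cZ$-stable.
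\end{abstract}

\maketitle

\section{Introduction}

For simple separable nuclear C*-algebras, pureness is now known to be equivalent to tensorial absorption of the Jiang-Su algebra $\cZ$ (\cite{OA2}, \cite{EHSSTW}). The next question is how this regularity interacts with symmetries. Archey, Buck, Mohammadkarimi, Phillips, and Seth \cite{ABMPS} prove that several kinds of crossed products of pure C*-algebras are pure. For compact groups they assume either finite Rokhlin dimension with commuting towers or the restricted tracial Rokhlin property with comparison.

For discrete amenable groups, no Rokhlin hypothesis should be needed. Szab\'o \cite[Conjecture A]{Sz3} conjectured that every action of such a group on a simple separable nuclear $\cZ$-stable C*-algebra is \emph{equivariantly $\cZ$-stable}, that is, cocycle conjugate to its tensor product with the trivial action on $\cZ$. This line of work began with Matui and Sato \cite{MS2}. The purely infinite case is in \cite{Sz2}. Szab\'o and Wouters \cite{SW} reduced the finite case to an equivariant form of uniform property~$\Gamma$, and OpenAI \cite{OA1} recently verified this property for unital algebras. Gardella \cite{Ga} has extended the unital result to amenable actions of arbitrary countable groups.

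The corresponding statement for compact groups is false (Example~\ref{E_Sharp}). The symmetry to which one can hope to apply Szab\'o's principle is the dual one, an action of the representation category on the crossed product. This leads to actions of unitary tensor categories, which also include anomalous group actions and the symmetries underlying finite index inclusions. Evington, Gir\'on Pacheco, and Jones \cite{EGJ} defined equivariant $\cZ$-stability in this setting, characterized it by central sequences, and verified it for a class of AF actions. We prove that it is automatic.

\begin{thm}\label{T_Main}
Let $A_0$ be a simple separable unital nuclear $\cZ$-stable C*-algebra, and let $\cC$ be an amenable unitary tensor category with countably many irreducible objects. Then every action of $\cC$ on $A_0$ is equivariantly $\cZ$-stable.
\end{thm}

For compact groups this gives an exact criterion, which runs in the direction opposite to the permanence results of \cite{ABMPS}.

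\begin{thm}\label{T_Cpt}
Let $\alpha$ be an action of a second countable compact group $G$ on a separable unital nuclear C*-algebra $M$, and suppose that $C^*(G,M,\alpha)$ is simple. The following are equivalent:
\begin{enumerate}
\item $C^*(G,M,\alpha)$ is pure.
\item $C^*(G,M,\alpha)$ is $\cZ$-stable.
\item $\alpha$ is equivariantly $\cZ$-stable.
\end{enumerate}
When these hold, $M$ is $\cZ$-stable, and so are $M^H$ and $C^*(H,M,\alpha|_H)$ for every closed subgroup $H\subseteq G$.
\end{thm}

For minimal actions whose fixed point algebra is a Kirchberg algebra, Izumi \cite{Iz2} has proved a stronger absorption theorem. The main work here is in the stably finite case. We do not treat stably projectionless algebras.

The proof for groups in \cite{OA1} takes commuting copies of an invariant subalgebra of the central sequence algebra and applies the central limit theorem. A tensor category does not act on the central sequence algebra by automorphisms. An object $\rho$ only provides a second embedding $x\mapsto\rho(x)$ into a larger algebra. This causes two difficulties. First, the associated averaging maps need not carry traces to traces. Second, if $y$ is a much faster central sequence than $x$, then $y$ commutes with $\rho(x)$, but $\rho(y)$ need not commute with $x$. So the errors in a sum of independent copies need not be orthogonal.

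We deal with the first difficulty by averaging a whole partition of unity over a F{\o}lner set and taking square roots. A rank estimate shows that the resulting elements are far from the center. We deal with the second by replacing sums of independent copies with a multilinear form of degree seven with pseudorandom signs. This produces invariant projections modulo traces. A further counting argument and a Jordan-Wigner transformation then produce invariant matrix units, and a categorical version of property~(SI) removes the tracially small remainder.

Several ingredients are borrowed. The use of the Powers-St{\o}rmer inequality with F{\o}lner sets goes back to Connes \cite{Co}, and Popa \cite{Po} developed amenability for subfactors. That inequality and the independence of commuting copies under extreme traces are also used in \cite{OA1}. The signs play the role of a randomness extractor in the sense of \cite{CG}. The last step adapts the arguments of Matui and Sato \cite{MS} and Szab\'o \cite{Sz3}, using Izumi's theory of sectors \cite{Iz}.

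Section~\ref{S_Pre} contains notation, the results we quote, and the basic properties of the averaging maps. Sections~\ref{S_Proj} and~\ref{S_Mat} construct invariant projections and invariant matrix units modulo traces. Theorem~\ref{T_Main} is proved in Section~\ref{S_SI} and Theorem~\ref{T_Cpt} in Section~\ref{S_Cpt}. Section~\ref{S_Ex} gives examples.

\section{Preliminaries}\label{S_Pre}

\subsection{Tensor Categories and Endomorphisms}

A unitary tensor category is a semisimple rigid C*-tensor category with simple unit. We refer to \cite[Chapter 2]{NT}. Write $d$ for the intrinsic dimension, $N_{\sigma\theta}^{\rho}$ for the multiplicity of $\rho$ in $\sigma\otimes\theta$, and $\Gamma_X$ for the operator of fusion with $X$ on $\ell^2$ of the set of irreducible classes. One has
\[
\|\Gamma_X\|=\lim_{n\to\infty}\dim\operatorname{Hom}\bigl(1,(X\otimes\ov X)^{\otimes n}\bigr)^{1/2n}\le d(X).
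\]
The category is \emph{amenable} if equality holds for every $X$.

An action of $\cC$ on $A_0$ is a unitary tensor functor from $\cC$ to the category of nondegenerate C*-correspondences over $A_0$. Fix a free ultrafilter $\omega$. By the main theorem of \cite{EGJ}, the action is equivariantly $\cZ$-stable if and only if there is a unital homomorphism $\cZ\to(A_0)_\omega\cap A_0'$ such that every $x=(x_n)$ in its range satisfies
\begin{equation}\label{Eq_Inv}
\lim_{n\to\omega}\|x_n\xi-\xi x_n\|=0
\end{equation}
for every vector $\xi$ in every correspondence of the action. As usual, reindexing shows that it does not matter whether such criteria are stated for ultrapowers or for sequence algebras.

\begin{ntn}\label{N_Main}
Through Section~\ref{S_SI}, $A_0$ and $\cC$ are as in Theorem~\ref{T_Main}, and an action is fixed. Set $A=A_0\otimes K$ and $e=1\otimes e_{11}$, and identify $A_0$ with $eAe$. After stabilization, each nonzero correspondence of the action is given by a nondegenerate endomorphism of $A$ of finite index. Write
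\[
(\rho,\sigma)=\{v\in M(A)\colon v\rho(a)=\sigma(a)v \text{ for all } a\in A\}.
\]
Let $\cD$ be the category generated by these endomorphisms under composition, conjugation, direct sums, and subobjects, with \emph{all} intertwiners as morphisms. Since $A$ is simple and stable, $\cD$ is a unitary tensor category; see \cite{Iz}. Let $\cI$ be a set of representatives of its irreducible objects, with $\id\in\cI$. It is countable. For $\rho\in\cI$, fix isometries $r_\rho\in(\id,\ov\rho\rho)$ and $\ov r_\rho\in(\id,\rho\ov\rho)$ with
\[
\rho(r_\rho)^*\ov r_\rho=r_\rho^*\ov\rho(\ov r_\rho)=d(\rho)^{-1}.
\]
\end{ntn}

For a nonempty finite set $\Lambda\subseteq\cI$ and $\sigma\in\cI$, define
\[
|\Lambda|=\sum_{\rho\in\Lambda}d(\rho)^2
\qquad\text{and}\qquad
b_\sigma(\Lambda)=\frac1{|\Lambda|}\sum_{\theta\in\Lambda}\sum_{\rho\notin\Lambda}\frac{N_{\sigma\theta}^\rho d(\rho)d(\theta)}{d(\sigma)}.
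\]

\begin{lem}\label{L_Folner}
For every finite set $S\subseteq\cI$ and $\beta>0$, there is $\Lambda$ such that $b_\sigma(\Lambda)<\beta$ for all $\sigma\in S$.
\end{lem}

\begin{proof}
Let $\rho_X$ be the endomorphism associated with an object $X$ of $\cC$. A unitary tensor functor is faithful and does not increase intrinsic dimensions, so
\[
d(X)=\|\Gamma_X\|\le\|\Gamma_{\rho_X}\|\le d(\rho_X)\le d(X).
\]
Equality of $\|\Gamma_\rho\|$ and $d(\rho)$ passes to direct summands, since the first is subadditive and the second is additive. Therefore $\cD$ is amenable. The conclusion is now the F{\o}lner condition of \cite[Theorem 4.6]{HI}, because $\sum_\rho N_{\sigma\theta}^\rho d(\rho)d(\theta)/d(\sigma)=d(\theta)^2$.
\end{proof}

\subsection{Central Sequences and Traces}

Let $D=\ov{AA_\omega A}$. Then $M(A)\subseteq M(D)$, each object of $\cD$ extends to a unital endomorphism of $M(D)$, and intertwining relations extend as well. Let $E_\rho$ be the image of $A_\omega\cap\rho(A)'$ in $M(D)$, and set $F=E_{\id}$. Thus $F$ is Kirchberg's central sequence algebra \cite{Ki}. Its elements commute with $M(A)$, and $x\mapsto xe$ identifies it with $(A_0)_\omega\cap A_0'$. It contains a unital copy of $\cZ$.

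Both $F$ and $\rho(F)$ are contained in $E_\rho$. For $x\in F$ we write
\[
\partial_\rho x=\rho(x)-x\in E_\rho.
\]
Condition~(\ref{Eq_Inv}) holds for every element of
\[
F^\cD=\{x\in F\colon\partial_\rho x=0\text{ for all }\rho\in\cI\}.
\]
So our aim is to construct a unital homomorphism $\cZ\to F^\cD$.

The formula $\E_\rho(z)=\ov r_\rho^*z\ov r_\rho$ defines a conditional expectation $E_\rho\to F$. Since $z=d(\rho)\rho(r_\rho)^*z\ov r_\rho$ for $z\in E_\rho$, we have the Pimsner-Popa inequality
\begin{equation}\label{Eq_PP}
z^*z\le d(\rho)^2\,\E_\rho(z^*z).
\end{equation}
Define unital completely positive maps on $F$ by
\[
\ph_\rho=\E_\rho\circ\rho
\qquad\text{and}\qquad
\Phi_\Lambda=\frac1{|\Lambda|}\sum_{\rho\in\Lambda}d(\rho)^2\ph_\rho.
\]
They are $F^\cD$-bimodule maps.

If $A_0$ has no tracial state, then it is purely infinite \cite{Ro}. In that case we will only need Lemma~\ref{L_Avg}(\ref{I_Fus}) from the rest of this section, together with the $\ep$-test. So suppose $T(A_0)\ne\varnothing$.

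A \emph{limit trace} $\tau$ is the limit along $\omega$ of a sequence of tracial states on $A_0$, each extended to $A$ in the usual way. For $z\in E_\rho$ and $p=1,2$, set
\[
\tau_\rho(z)=\tau(\rho(e)z)
\qquad\text{and}\qquad
\|z\|_{p,\rho}=\sup_\tau\tau_\rho(|z|^p)^{1/p}.
\]
Then $\tau_\rho$ is a bounded trace on $E_\rho$. We omit the subscript when $\rho=\id$. We write $d_\tau$ for the dimension function of a trace $\tau$, extended to matrices without normalization.

\begin{lem}\label{L_Tr}
For $\rho\in\cI$ there is a constant $C_\rho\ge1$ such that, for every limit trace $\tau$, the following hold.
\begin{enumerate}
\item\label{I_Tr1} For $x\in F_+$, we have $C_\rho^{-1}\tau(x)\le\tau_\rho(x)\le C_\rho\tau(x)$ and $\tau_\rho(\rho(x))\le C_\rho\|x\|_1$.
\item\label{I_Tr2} For $z\in(E_\rho)_+$, we have $\tau(\E_\rho(z))\le C_\rho\tau_\rho(z)$.
\item\label{I_Tr3} For any $n$ and $x_1,\dots,x_n\in F$, the matrix $G=[\ph_\rho(x_i^*x_j)]_{i,j}$ satisfies $d_\tau(G)\le C_\rho$.
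\end{enumerate}
\end{lem}

\begin{proof}
Let $q,q'\in A$ be nonzero projections. By simplicity, there are $w_1,\dots,w_m\in A$ with $q=\sum_iw_i^*w_i$ and $w_iw_i^*\le q'$. Hence
\[
\tau(\rho(q)z)\le m\,\tau(\rho(q')z)\qquad\text{for all }z\in(E_\rho)_+,
\]
and likewise with $\id$ in place of $\rho$. Comparing $e$ and $\rho(e)$ gives the first part of (\ref{I_Tr1}). The second part holds because $\tau_\rho\circ\rho$ is $\tau(\rho(e))$ times a limit trace.

For (\ref{I_Tr2}), use $\ov r_\rho e\ov r_\rho^*\le\rho\ov\rho(e)$ to get $\tau(\E_\rho(z))\le\tau(\rho(\ov\rho(e))z)$, and compare $\ov\rho(e)$ with $e$.

For (\ref{I_Tr3}), let $\xi$ be the row with entries $\rho(x_i)\ov r_\rho e$. Then $\xi^*\xi=(1_n\otimes e)G$ and $\xi=\rho\ov\rho(e)\xi$. So $d_\tau(G)\le\tau(\rho\ov\rho(e))$, which is bounded independently of $\tau$.
\end{proof}

By (\ref{I_Tr3}) and subadditivity of dimension functions, with $C_\Lambda=\sum_{\rho\in\Lambda}C_\rho$ we have
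\begin{equation}\label{Eq_Rank}
d_\tau\bigl([\Phi_\Lambda(x_i^*x_j)]_{i,j}\bigr)\le C_\Lambda.
\end{equation}
The point is that this bound does not depend on the size of the matrix.

Let $\ov E_\rho$ and $\ov F$ be the quotients of $E_\rho$ and $F$ by the ideals on which $\|\cdot\|_{2,\rho}$ and $\|\cdot\|_2$ vanish. By Lemma~\ref{L_Tr}, $\ov F\subseteq\ov E_\rho$, and the maps $\rho$, $\E_\rho$, and $\ph_\rho$ descend to the quotients. Let $\ov F^\cD$ consist of the elements of $\ov F$ annihilated by every $\partial_\rho$.

We will use the following result once, in Lemma~\ref{L_Pair}.

\begin{thm}[Theorem I, Proposition 4.6, and Lemma 4.7 of \cite{CETWW}]\label{T_CETWW}
The tracial state space $T(F)$ is the closed convex hull of the states $x\mapsto\tau(ax)/\tau(a)$, for limit traces $\tau$ and nonzero $a\in(A_0)_+$. If $x,y\in F_+$ satisfy $d_\lambda(x)<d_\lambda(y)$ for all $\lambda\in T(F)$, then $x\precsim y$ in $F$.
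\end{thm}

\subsection{Reindexing}

We use Kirchberg's $\ep$-test \cite[Lemma A.1]{Ki} in the following form. Consider countably many conditions on finitely many bounded variables. Suppose each condition says that a fixed expression in the variables and their images under objects of $\cD$ vanishes in norm, in $\|\cdot\|_{p,\rho}$, or under all limit traces. If every finite set of the conditions can be satisfied up to arbitrarily small errors, then all of them can be satisfied exactly.

\begin{lem}\label{L_Copy}
Let $B\subseteq F$ be a separable unital subalgebra, and for $\rho\in\cI$ let $\Sigma_\rho\subseteq E_\rho$ be separable. There is a unital homomorphism $\iota\colon B\to F$ such that, for all $\rho\in\cI$:
\begin{enumerate}
\item $\iota(B)$ commutes with $\Sigma_\rho$.
\item\label{I_Cp2} The assignments $x\mapsto\iota(x)$ and $\rho(x)\mapsto\rho(\iota(x))$ extend to a homomorphism $C^*(B,\rho(B))\to E_\rho$ which preserves $\|\cdot\|_{1,\rho}$ and $\|\cdot\|_{2,\rho}$.
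\item\label{I_Cp3} Suppose $q\in B$ and $c\in\mathbb C$ satisfy $\tau(aq)=c\tau(a)$ for all $a\in A_0$ and all limit traces $\tau$. Then $\tau_\rho(z\iota(q))=c\tau_\rho(z)$ for all $z\in\Sigma_\rho$ and all $\tau$.
\end{enumerate}
For (\ref{I_Cp3}) we fix countably many such $q$ in advance.
\end{lem}

\begin{proof}
Represent countable dense subsets of $B$ and of the $\Sigma_\rho$ by bounded sequences $(x_n)$ and $(z_n)$ in $A$. The norms and seminorms in (\ref{I_Cp2}), and the centrality of $B$, are described by countably many limits along $\omega$. For each fixed $n$, we also have $\lim_{k\to\omega}\|[x_k,z_n]\|=0$, and
\[
\lim_{k\to\omega}\ \sup_{\lambda\in T(A_0)}\bigl|\lambda(a q_k)-c\lambda(a)\bigr|=0
\qquad\text{for }a=\rho(e)z_n\rho(e).
\]
The last statement follows from the hypothesis on $q$, because $a$ is a finite sum of products $vw$ with $v\in Ae$ and $w\in eA$. Choose $k(n)$ at which the first $n$ instances of each of these limits are attained to within $1/n$. Then set $\iota(x)=(x_{k(n)})_n$.
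\end{proof}

By \emph{successive copies} of $B$ we mean homomorphisms $\iota_1,\iota_2,\dots$ obtained by applying Lemma~\ref{L_Copy} repeatedly. At each step, $\Sigma_\rho$ contains the C*-algebra generated by the earlier copies and their images under $\rho$. For $k<l$, we then have
\begin{equation}\label{Eq_Comm}
\begin{gathered}
{}[\iota_l(B),\iota_k(B)]=0,\qquad[\iota_l(B),\rho(\iota_k(B))]=0,\\
[\rho(\iota_l(B)),\rho(\iota_k(B))]=0.
\end{gathered}
\end{equation}
In general $\rho(\iota_l(B))$ does not commute with $\iota_k(B)$. By lifting, we may also take successive copies of separable subalgebras of $\ov F$.

\subsection{The Averaging Maps}

\begin{lem}\label{L_Avg}
Let $\sigma\in\cI$, and let $\Lambda\subseteq\cI$ be finite and nonempty.
\begin{enumerate}
\item\label{I_Fus} For $\theta\in\cI$,
\[
d(\theta)^2\,\ph_\sigma\circ\ph_\theta=\sum_{\rho\in\cI}\frac{N_{\sigma\theta}^\rho d(\rho)d(\theta)}{d(\sigma)}\,\ph_\rho.
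\]
\item\label{I_Bd} There are completely positive maps $\Psi_\pm\colon F\to E_\sigma$ with $\Psi_\pm(1)=b_\sigma(\Lambda)$ and $\partial_\sigma\circ\Phi_\Lambda=\Psi_+-\Psi_-$.
\item\label{I_PS} If $p_1,\dots,p_m\in F_+$ satisfy $\sum_ap_a\le1$, and $y_a=\Phi_\Lambda(p_a)^{1/2}$, then
\[
\sum_a\tau_\sigma\bigl((\partial_\sigma y_a)^2\bigr)\le2C_\sigma b_\sigma(\Lambda)
\]
for every limit trace $\tau$.
\item\label{I_Lift} The quotient map $F^\cD\to\ov F^\cD$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
For $\rho,\theta\in\cI$, define a completely positive map $\Psi_{\rho,\theta}\colon F\to E_\sigma$ by
\[
\Psi_{\rho,\theta}(x)=\frac{d(\rho)d(\theta)}{d(\sigma)}\sum_vv^*\rho(x)v.
\]
Here $v$ runs through an orthonormal basis of isometries in $(\sigma,\rho\ov\theta)$. This space has dimension $N_{\sigma\theta}^\rho$, and the sum does not depend on the basis. We claim that
\begin{equation}\label{Eq_Marg}
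d(\theta)^2\sigma(\ph_\theta(x))=\sum_\rho\Psi_{\rho,\theta}(x)
\qquad\text{and}\qquad
d(\rho)^2\ph_\rho(x)=\sum_\theta\Psi_{\rho,\theta}(x).
\end{equation}

For the first formula, write $\sigma\theta(x)=\sum_{\rho,s}s\rho(x)s^*$, with $s$ running through orthonormal bases of the spaces $(\rho,\sigma\theta)$. By Frobenius reciprocity, the elements $v=s^*\sigma(\ov r_\theta)$ form an orthogonal basis of $(\sigma,\rho\ov\theta)$, with $v^*v=d(\rho)/(d(\sigma)d(\theta))$. Substituting in $\sigma(\ph_\theta(x))=\sigma(\ov r_\theta)^*\sigma\theta(x)\sigma(\ov r_\theta)$ gives the formula.

For the second, let $s$ run through orthonormal bases of the spaces $(\ov\theta,\ov\rho\sigma)$. Since $x$ commutes with $M(A)$, we have $x=\sum_{\theta,s}sxs^*$. The elements $v=\rho(s)^*\ov r_\rho$ form an orthogonal basis of $(\sigma,\rho\ov\theta)$, with $v^*v=d(\theta)/(d(\sigma)d(\rho))$. Substituting in $\ph_\rho(x)=\ov r_\rho^*\rho(x)\ov r_\rho$ proves the claim.

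For an isometry $v\in(\sigma,\rho\ov\theta)$, Frobenius reciprocity gives $v\ov r_\sigma=\rho(w)\ov r_\rho$ for an isometry $w\in(\ov\rho,\ov\theta\ov\sigma)$. So $\E_\sigma(v^*\rho(x)v)=\ph_\rho(x)$. Applying $\E_\sigma$ to the first formula in (\ref{Eq_Marg}) now gives (\ref{I_Fus}).

For (\ref{I_Bd}), take
\[
\Psi_+=\frac1{|\Lambda|}\sum_{\theta\in\Lambda,\ \rho\notin\Lambda}\Psi_{\rho,\theta}
\qquad\text{and}\qquad
\Psi_-=\frac1{|\Lambda|}\sum_{\rho\in\Lambda,\ \theta\notin\Lambda}\Psi_{\rho,\theta}.
\]
The identity follows from (\ref{Eq_Marg}). Clearly $\Psi_+(1)=b_\sigma(\Lambda)$, and $\Psi_-(1)=\Psi_+(1)$ because $\Phi_\Lambda$ is unital.

The Powers-St{\o}rmer inequality gives
\[
\tau_\sigma\bigl((\partial_\sigma y_a)^2\bigr)\le\tau_\sigma\bigl(|\Psi_+(p_a)-\Psi_-(p_a)|\bigr)\le\tau_\sigma\bigl(\Psi_+(p_a)+\Psi_-(p_a)\bigr).
\]
Summing over $a$ proves (\ref{I_PS}).

For (\ref{I_Lift}), let $x\in F$ lift an element of $\ov F^\cD$. Then $\Phi_\Lambda(x)$ is another lift, and $\|\partial_\sigma\Phi_\Lambda(x)\|\le2b_\sigma(\Lambda)\|x\|$. Apply Lemma~\ref{L_Folner} and the $\ep$-test.
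\end{proof}

\section{Invariant Projections}\label{S_Proj}

In this section and the next, we assume $T(A_0)\ne\varnothing$. We prove here that $\ov F^\cD$ contains projections which divide all traces evenly. The first step is to find a large family of centered elements which, taken together, is almost invariant. We have no control over any individual member of the family.

\begin{lem}\label{L_Col}
Let $S\subseteq\cI$ be finite and let $\delta>0$. There are a separable unital subalgebra $B\subseteq F$ and selfadjoint elements $z_1,\dots,z_m\in B$, each a finite sum of commutators of elements of $B$, with the following properties.
\begin{enumerate}
\item The element $Q=\sum_az_a^2$ satisfies $Q\le4$ and $\|Q-1\|_1\le\delta$.
\item For $\sigma\in S$, we have $\bigl\|\sum_a(\partial_\sigma z_a)^2\bigr\|_{1,\sigma}\le\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\Lambda$ such that $2C_\sigma b_\sigma(\Lambda)<\delta/4$ for $\sigma\in S$. Let $k$ be a large integer, to be specified at the end. Fix a unital copy of $\cZ$ in $F$.

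The algebra $\cZ$ has strict comparison and contains a selfadjoint element whose spectral measure is Lebesgue measure on $[0,1]$. Apply a sufficiently fine partition of unity to this element. We obtain $p_1,\dots,p_m\in\cZ_+$ with sum $1$, and elements $x_{a,1},\dots,x_{a,k}\in\cZ$ with $x_{a,i}^*x_{a,j}=\delta_{ij}p_a$. Set
\[
y_a=\Phi_\Lambda(p_a)^{1/2}
\qquad\text{and}\qquad
G=\bigl[\Phi_\Lambda(x_{a,i}^*x_{b,j})\bigr]_{(a,i),(b,j)}.
\]
Let $B$ be the unital C*-algebra generated by the entries of $G$. It contains the $y_a$, and $\sum_ay_a^2=1$.

Let $\lambda\in T(B)$. Since $1_k\otimes y_a^2$ is a corner of $G$, we have $k\,d_\lambda(y_a)\le d_\lambda(G)$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{Eq_Cent}
\sum_a\lambda(y_a)^2\le\sum_ad_\lambda(y_a)\lambda(y_a^2)\le\frac{d_\lambda(G)}k.
\end{equation}

Let $T\subseteq T(B)$ be the closed convex hull of the restrictions of the limit traces. By (\ref{Eq_Rank}) and lower semicontinuity, $d_\tau(G)\le C_\Lambda$ for all $\tau\in T$. Fix $\tau\in T$, and write $\tau=\int\lambda\,d\mu(\lambda)$ with $\mu$ concentrated on the extreme traces. In $L^2(B,\tau)^m$, consider the closed convex hull of the tuples $(uy_au^*)_a$, for unitaries $u\in B$. Its element of least norm is the tuple of center-valued traces of the $y_a$. By (\ref{Eq_Cent}), the square of its norm is
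\[
\int\sum_a\lambda(y_a)^2\,d\mu(\lambda)\le\frac{d_\tau(G)}k\le\frac{C_\Lambda}k.
\]

Let $\Theta$ range over convex combinations of inner automorphisms of $B$. The quantity $\sum_a\tau(\Theta(y_a)^2)$ is convex in $\Theta$, and is affine and continuous in $\tau$. The minimax theorem therefore gives a single $\Theta$ such that
\[
\sum_a\tau\bigl(\Theta(y_a)^2\bigr)\le\eta^2\quad\text{for all }\tau\in T,
\qquad\text{where }\eta=(2C_\Lambda/k)^{1/2}.
\]

Set $z_a=y_a-\Theta(y_a)$. This is a sum of commutators. Since $\sum_a\Theta(y_a)^2\le1$, we have $Q\le4$. Writing $Q-1=\sum_a\bigl(z_a(z_a-y_a)+(z_a-y_a)y_a\bigr)$ and using the Cauchy-Schwarz inequality gives $\|Q-1\|_1\le3\eta$. Finally, Lemma~\ref{L_Avg}(\ref{I_PS}) and Lemma~\ref{L_Tr}(\ref{I_Tr1}) give
\[
\Bigl(\sum_a\tau_\sigma\bigl((\partial_\sigma z_a)^2\bigr)\Bigr)^{1/2}\le\tfrac12\delta^{1/2}+2C_\sigma^{1/2}\eta.
\]
Both conclusions hold when $k$ is large enough.
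\end{proof}

To combine the family into a single element, we use the following signs. Write $[N]=\{1,\dots,N\}$.

\begin{lem}\label{L_Signs}
Fix $m$. For all sufficiently large $N$ there is a function $g\colon[N]^7\times[m]^7\to\{\pm1\}$ with the following property. Let $j\in[7]$, and let $(l,\ba)$ and $(l',\ba')$ be distinct elements of $[N]\times[m]^7$. Consider the numbers $g(\bl,\ba)g(\bl',\ba')$, where $l_j=l$, $l_j'=l'$, and the other six coordinates of $\bl$ and $\bl'$ agree. Arrange them as an $N^3\times N^3$ matrix $R$, with three of these coordinates indexing the rows and three indexing the columns. Then $\|R\|\le N^{7/4}$.
\end{lem}

\begin{proof}
Choose the values of $g$ independently and uniformly. Each $R$ then has independent uniform entries $\pm1$. The standard bound for such matrices shows that $\|R\|>N^{7/4}$ has probability at most $2\exp(-cN^3)$ for large $N$, where $c>0$ is universal. There are only $O(N^2)$ matrices to consider.
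\end{proof}

For such a matrix $R$ and elements $U_\mu,V_\nu$ of any C*-algebra, writing the sum as a row times $R$ times a column gives
\begin{equation}\label{Eq_Flat}
\Bigl\|\sum_{\mu,\nu\in[N]^3}R_{\mu\nu}U_\mu V_\nu\Bigr\|\le N^{19/4}\max_\mu\|U_\mu\|\max_\nu\|V_\nu\|.
\end{equation}

\begin{lem}\label{L_Chaos}
There is a universal constant $s_0>0$ for which the following holds. Let $S$, $\delta$, $B$, $z_a$, and $Q$ be as in Lemma~\ref{L_Col}. Take $7N$ successive copies $B^{i,l}$ of $B$, for $(i,l)\in[7]\times[N]$ in lexicographic order. Write $z_a^{i,l}$ and $Q^{i,l}$ for the corresponding elements. With $g$ as in Lemma~\ref{L_Signs}, define the selfadjoint element
\[
Y=N^{-7/2}\sum_{\bl\in[N]^7}\sum_{\ba\in[m]^7}g(\bl,\ba)\,z_{a_1}^{1,l_1}z_{a_2}^{2,l_2}\cdots z_{a_7}^{7,l_7}.
\]
If $N$ is sufficiently large, then:
\begin{enumerate}
\item\label{I_Ch1} $\|\partial_\sigma Y\|_{2,\sigma}\le500\,\delta^{1/2}$ for all $\sigma\in S$.
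\item\label{I_Ch2} Let $\lambda$ be a tracial state on the algebra generated by the $B^{i,l}$ which is multiplicative across these copies. Suppose that
\[
\Bigl|\frac1N\sum_l\lambda(Q^{i,l})-1\Bigr|\le\frac12\qquad\text{for all }i\in[7].
\]
Then $|\lambda(\exp(\sqrt{-1}\,sY))|\le1-2^{-10}s^2$ whenever $|s|\le s_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Implied constants in this proof depend only on $m$ and $S$.

(\ref{I_Ch1}) Telescoping gives $\partial_\sigma Y=\sum_{j=1}^7Y_j$, where
\[
Y_j=N^{-7/2}\sum_{\bl,\ba}g(\bl,\ba)\Bigl(\prod_{i<j}\sigma(z_{a_i}^{i,l_i})\Bigr)\bigl(\partial_\sigma z_{a_j}^{j,l_j}\bigr)\Bigl(\prod_{i>j}z_{a_i}^{i,l_i}\Bigr).
\]
Fix $j$. Consider the algebras $\sigma(B^{i,l})$ for $i<j$, and $B^{i,l}$ for $i>j$. By (\ref{Eq_Comm}), they commute with each other, and they commute with both $B^{j,l'}$ and $\sigma(B^{j,l'})$ for all $l'$. This is the reason for the order of the telescoping.

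Expand $\tau_\sigma(Y_j^*Y_j)$ as a sum over $(\bl,\ba)$ and $(\bl',\ba')$. Suppose $l_i\ne l_i'$ for some $i\ne j$. The factor with index $(i,l_i)$ is then a sum of commutators from an algebra which commutes with all the other factors. Since $\tau_\sigma$ is a trace, this term is zero. So we may assume $l_i=l_i'$ for all $i\ne j$.

Next fix distinct pairs $(l_j,\ba)$ and $(l_j',\ba')$, and sum over the other six coordinates. By (\ref{Eq_Flat}) the result is $O(N^{19/4})$. There are $O(N^2)$ such choices, so their total contribution is $O(N^{2+19/4-7})=O(N^{-1/4})$.

The remaining terms have $(\bl,\ba)=(\bl',\ba')$. Their sum is
\[
N^{-7}\sum_{\bl}\tau_\sigma\Bigl(\prod_{i<j}\sigma(Q^{i,l_i})\cdot\sum_a\bigl(\partial_\sigma z_a^{j,l_j}\bigr)^2\cdot\prod_{i>j}Q^{i,l_i}\Bigr)\le4^6\delta,
\]
because the seven factors are positive and commute. Thus
\[
\|\partial_\sigma Y\|_{2,\sigma}\le7\bigl(4^6\delta+O(N^{-1/4})\bigr)^{1/2}.
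\]
Since $7\cdot4^3<500$, this proves (\ref{I_Ch1}).

(\ref{I_Ch2}) We have $\lambda(z_a^{i,l})=0$, so $\lambda(Y)=0$. In the expansion of $\lambda(Y^2)$, only terms with $\bl=\bl'$ survive. Those with $\ba\ne\ba'$ contribute $O(N^{1+19/4-7})$, by (\ref{Eq_Flat}). Therefore
\[
\lambda(Y^2)=\prod_{i=1}^7\Bigl(\frac1N\sum_l\lambda(Q^{i,l})\Bigr)+O(N^{-5/4}),
\]
which lies in $[2^{-8},2^5]$ for large $N$.

Let $Y'$ be the random variable obtained by replacing the tuples $(z_a^{i,l})_a$ in the definition of $Y$ with independent centered Gaussian vectors having covariances $\lambda(z_a^{i,l}z_b^{i,l})$. These covariances are real and symmetric because $\lambda$ is a trace. Then $Y'$ has variance $\lambda(Y^2)$.

In the expansions of the fourth moments of $Y$ and $Y'$, a term vanishes if some copy occurs exactly once. The terms in which each copy that occurs does so exactly twice agree in the two expansions. There are $O(N^{13})$ other terms, each of size $O(N^{-14})$. So the fourth moments differ by $O(N^{-1})$.

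Now $Y'$ is linear in each of seven independent Gaussian vectors. Applying Minkowski's inequality one vector at a time bounds its fourth moment by $3^7$ times the square of its variance. Hence $\lambda(Y^4)$ is bounded by a universal constant for large $N$. The conclusion follows from Taylor's formula.
\end{proof}

\begin{prp}\label{P_Gamma}
For every $m\ge1$ there are projections $q_1,\dots,q_m\in\ov F^\cD$ with sum $1$ such that $\tau(aq_i)=\tau(a)/m$ for all $a\in A_0$, all $i$, and all limit traces $\tau$.
\end{prp}

\begin{proof}
Fix a finite set $S\subseteq\cI$, an integer $k_0\ge1$, and $\ep>0$. Set $s=s_0/k_0$, and choose $n$ such that $(1-2^{-10}s^2)^n<\ep$. Then choose $\delta>0$ such that $500ns\delta^{1/2}<\ep$ and $14n\delta<\ep$. Apply Lemma~\ref{L_Col}. Using $7nN$ successive copies of $B$, in $n$ consecutive batches, form elements $Y^{(1)},\dots,Y^{(n)}$ as in Lemma~\ref{L_Chaos}. Set
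\[
w=\exp\Bigl(\sqrt{-1}\,s\sum_{r=1}^nY^{(r)}\Bigr).
\]
By Duhamel's formula and Lemma~\ref{L_Chaos}(\ref{I_Ch1}), we have $\|\partial_\sigma w\|_{2,\sigma}<\ep$ for $\sigma\in S$.

Let $a\in A_0$ be a positive contraction, and let $\tau$ be a limit trace. Then $x\mapsto\tau(ax)$ is a trace on the separable algebra generated by all the copies, and it is dominated by $\tau$. Write it as $\int\lambda\,d\mu(\lambda)$, with $\mu$ concentrated on the extreme tracial states. Extreme tracial states are multiplicative across commuting subalgebras which together generate the algebra.

We have $\int\lambda(|Q^{i,l}-1|)\,d\mu(\lambda)\le\delta$ for every copy. By Markov's inequality, the set of $\lambda$ for which the hypothesis of Lemma~\ref{L_Chaos}(\ref{I_Ch2}) fails in some batch has measure at most $14n\delta$. For every other $\lambda$, and for $1\le|k|\le k_0$, we have
\[
|\lambda(w^k)|\le(1-2^{-10}s^2)^n<\ep.
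\]
Therefore $|\tau(aw^k)|\le2\ep$.

The $\ep$-test now gives a unitary $w\in\ov F^\cD$ such that $\tau(aw^k)=0$ for all $k\ne0$, all $a\in A_0$, and all $\tau$. Thus $\tau(af(w))=\tau(a)\int f$ for every continuous function $f$ on the circle, the integral being taken with respect to Haar measure. Approximate the indicator functions of $m$ equal arcs by continuous functions, and apply the $\ep$-test once more.
\end{proof}

\section{Invariant Matrix Units}\label{S_Mat}

In this section, we prove that $\ov F^\cD$ contains a unital copy of $M_2$. A \emph{symmetry} is a selfadjoint unitary. We start with two anticommuting symmetries, only one of which is invariant.

\begin{lem}\label{L_Pair}
There are symmetries $\gamma\in\ov F^\cD$ and $u\in\ov F$ such that $\gamma u=-u\gamma$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{P_Gamma} with $2m+1$ in place of $m$, and set $q=q_1+\dots+q_m$. By Theorem~\ref{T_CETWW}, every tracial state on $F$ factors through $\ov F$ and takes the value $m/(2m+1)$ on $q$. The same theorem, applied to positive lifts, shows that $q\precsim1-q$.

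Choose $v\in\ov F$ with $v^*v=q$ and $vv^*\le1-q$. Then $\gamma=2q-1$ anticommutes with the selfadjoint contraction $u=v+v^*$, and $\|1-u^2\|_1=1/(2m+1)$. Let $m\to\infty$ and apply the $\ep$-test.
\end{proof}

Averaging $u$ over a F{\o}lner set may give zero. The next lemma shows that the spectral projections of most copies of $u$ can still be distinguished after averaging, provided we first condition on the earlier copies.

\begin{lem}\label{L_Odd}
Let $S\subseteq\cI$ be finite and let $\delta>0$. There are selfadjoint elements $z_1,\dots,z_m\in\ov F$ and symmetries $\gamma_1,\dots,\gamma_m\in\ov F^\cD$ such that $\gamma_az_a=-z_a\gamma_a$ for all $a$, and, for all $\sigma\in S$,
\[
\Bigl\|\sum_az_a^2-1\Bigr\|_1\le\delta
\qquad\text{and}\qquad
\Bigl\|\sum_a(\partial_\sigma z_a)^2\Bigr\|_{1,\sigma}\le\delta.
\]
\end{lem}

\begin{proof}
Choose $\Lambda$ such that $4C_\sigma b_\sigma(\Lambda)\le\delta$ for $\sigma\in S$. Choose $n$ such that $(2C_\Lambda/n)^{1/2}\le\delta$. Take successive copies $(\gamma^{(j)},u^{(j)})$, for $j\in[n]$, of the pair in Lemma~\ref{L_Pair}. For a word $\kappa\in\{\pm\}^j$ with $0\le j\le n$, define
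\[
p_\kappa=\prod_{i\le j}\frac{1+\kappa_iu^{(i)}}2,\qquad P_\kappa=\Phi_\Lambda(p_\kappa),\qquad y_\kappa=P_\kappa^{1/2}.
\]
For fixed $j$, the $p_\kappa$ are orthogonal projections with sum $1$. They lift to orthogonal positive contractions in $F$. So Lemma~\ref{L_Avg}(\ref{I_PS}) and (\ref{Eq_Rank}) give
\begin{equation}\label{Eq_Words}
\sum_{|\kappa|=j}\tau_\sigma\bigl((\partial_\sigma y_\kappa)^2\bigr)\le\frac\delta2
\qquad\text{and}\qquad
\sum_{|\kappa|=j}d_\tau(y_\kappa)\le C_\Lambda.
\end{equation}

For $|\kappa|=j-1<n$, set
\[
z_\kappa=n^{-1/2}(y_{\kappa+}-y_{\kappa-})\qquad\text{and}\qquad\gamma_\kappa=\gamma^{(j)}.
\]
Conjugation by $\gamma^{(j)}$ exchanges $p_{\kappa+}$ and $p_{\kappa-}$. It commutes with $\Phi_\Lambda$ because $\gamma^{(j)}$ is invariant. So $\gamma_\kappa$ anticommutes with $z_\kappa$. The first part of (\ref{Eq_Words}) gives the required estimate on $\sum_\kappa(\partial_\sigma z_\kappa)^2$.

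It remains to estimate
\[
\sum_\kappa z_\kappa^2-1=-\frac1n\sum_\kappa(y_{\kappa+}y_{\kappa-}+y_{\kappa-}y_{\kappa+}).
\]
Fix $\tau$, and set
\[
t_j=\sum_{|\kappa|=j}\tau(P_\kappa^2)
\qquad\text{and}\qquad
c_j=\sum_{|\kappa|=j-1}\tau(P_{\kappa+}P_{\kappa-}).
\]
Since $P_\kappa=P_{\kappa+}+P_{\kappa-}$, we have $t_{j-1}-t_j=2c_j$. Also $t_0=1$ and $t_n\ge0$. Hence $\sum_jc_j\le\frac12$. Moreover,
\[
\tau(|y_{\kappa+}y_{\kappa-}|)\le d_\tau(y_{\kappa+})^{1/2}\,\tau(P_{\kappa+}P_{\kappa-})^{1/2}.
\]
The second part of (\ref{Eq_Words}) and two applications of the Cauchy-Schwarz inequality now give
\[
\tau\Bigl(\Bigl|\sum_\kappa z_\kappa^2-1\Bigr|\Bigr)\le\frac2n\sum_{j=1}^n(C_\Lambda c_j)^{1/2}\le\Bigl(\frac{2C_\Lambda}n\Bigr)^{1/2}\le\delta.
\]
Relabel the words of length less than $n$ by $[m]$.
\end{proof}

\begin{prp}\label{P_M2}
There is a unital homomorphism $M_2\to\ov F^\cD$.
\end{prp}

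\begin{proof}
Fix $S$ and $\delta$, and apply Lemma~\ref{L_Odd}. Take $N$ successive copies $(z_a^l,\gamma_a^l)_{a\in[m]}$ of the resulting family. After all of these, take $N$ successive copies $(q_a^l)_{a\in[m]}$ of the projections in Proposition~\ref{P_Gamma}. Define
\[
Z_l=m^{1/2}\sum_aq_a^lz_a^l
\qquad\text{and}\qquad
G_l=\sum_aq_a^l\gamma_a^l.
\]
The $G_l$ are commuting symmetries in $\ov F^\cD$. The $Z_l$ are commuting selfadjoint elements. The symmetry $G_l$ anticommutes with $Z_l$ and commutes with $Z_k$ for $k\ne l$. Since $\sigma(G_l)=G_l$, the same relations hold with $\partial_\sigma Z_k$ in place of $Z_k$. By Lemma~\ref{L_Copy}(\ref{I_Cp3}), for $\sigma\in S$ we have
\[
\tau_\sigma\bigl((\partial_\sigma Z_l)^2\bigr)=m\sum_a\tau_\sigma\bigl(q_a^l(\partial_\sigma z_a^l)^2\bigr)=\sum_a\tau_\sigma\bigl((\partial_\sigma z_a^l)^2\bigr)\le\delta.
\]

Now apply the Jordan-Wigner transformation. Set
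\[
X=N^{-1/2}\sum_{l=1}^NG_1G_2\cdots G_{l-1}Z_l
\qquad\text{and}\qquad
G=G_1G_2\cdots G_N.
\]
Then $X$ is selfadjoint and anticommutes with the invariant symmetry $G$. Conjugation by $G_l$ changes the sign of the $l$-th summand of $\partial_\sigma X$ and fixes the other summands. So these summands are orthogonal with respect to $\tau_\sigma$, and $\|\partial_\sigma X\|_{2,\sigma}^2\le\delta$.

The summands of $X$ anticommute with each other. Therefore
\[
X^2=\frac1N\sum_lZ_l^2=\frac1N\sum_l\sum_a(z_a^l)^2+\frac1N\sum_l\sum_a(mq_a^l-1)(z_a^l)^2.
\]
The first term on the right is within $\delta$ of $1$ in $\|\cdot\|_1$. In the second term, the summands for different $l$ are bounded independently of $N$, and they are orthogonal by Lemma~\ref{L_Copy}(\ref{I_Cp3}). So $\|X^2-1\|_1\le2\delta$ for large $N$.

Let $f(t)=\max(-1,\min(t,1))$. This function is odd and $1$-Lipschitz. Hence the selfadjoint contraction $f(X)$ anticommutes with $G$ and satisfies the same two estimates as $X$. The $\ep$-test gives two anticommuting symmetries in $\ov F^\cD$, and these generate a unital copy of $M_2$.
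\end{proof}

\section{Property (SI) and $\cZ$-Stability}\label{S_SI}

In this section, we pass from $\ov F^\cD$ to $F^\cD$ and prove Theorem~\ref{T_Main}. We need two results from the literature.

\begin{thm}[Theorem 7.5 of \cite{Iz}]\label{T_Iz}
Let $A$ be a simple $\sigma$-unital stable C*-algebra, and let $\rho$ be an irreducible endomorphism of $A$ of finite index which is not inner. Then for every $y\in A$ and every nonzero hereditary subalgebra $H\subseteq A$,
\[
\inf\{\|ay\rho(a)\|\colon a\in H_+,\ \|a\|=1\}=0.
\]
\end{thm}

\begin{lem}[Lemma 3.1 of \cite{MS}]\label{L_MS}
Let $A_0$ be a simple separable unital nuclear infinite dimensional C*-algebra, and let $\psi$ be a pure state on $A_0$. Then the identity map of $A_0$ is a pointwise norm limit of maps of the form
\[
x\mapsto\sum_{i,j,k=1}^n\psi(d_i^*xd_j)c_{i,k}^*c_{j,k},
\qquad\text{with }d_i,c_{i,k}\in A_0.
\]
\end{lem}

Call a pair $(h,f)$ of positive contractions in $F^\cD$ \emph{admissible} in either of the following two cases:
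\begin{itemize}
\item $T(A_0)\ne\varnothing$, $\|h\|_2=0$, and $\inf_{\tau,k}\tau(f^k)>0$.
\item $T(A_0)=\varnothing$ and $h=f=1$.
\end{itemize}
The proof of the next lemma is that of Matui and Sato, with Theorem~\ref{T_Iz} added to get the last relation. This is where it matters that $\cD$ contains all intertwiners.

\begin{lem}\label{L_Tower}
Let $(h,f)$ be admissible. There are $s_1,s_2\in F$ such that, for $\mu,\nu\in\{1,2\}$ and $\rho\in\cI\setminus\{\id\}$,
\[
fs_\mu=s_\mu,\qquad s_\mu^*s_\nu=\delta_{\mu\nu}h,\qquad s_\mu^*\rho(s_\nu)=0.
\]
\end{lem}

\begin{proof}
Regard $h$ and $f$ as elements of $(A_0)_\omega\cap A_0'$. We claim that it is enough to find $s_1,s_2\in(A_0)_\omega$ such that
\begin{equation}\label{Eq_SI}
fs_\mu=s_\mu,\qquad s_\mu^*xs_\nu=\delta_{\mu\nu}xh,\qquad s_\mu^*y\rho(s_\nu)=0
\end{equation}
for all $x\in A_0$, $\rho\in\cI\setminus\{\id\}$, and $y\in eA\rho(e)$. Indeed, the second relation implies $[s_\mu,x]^*[s_\mu,x]=0$, so $s_\mu$ defines an element of $F$. The third relation then says that $z=s_\mu^*\rho(s_\nu)\in E_\rho$ satisfies $eA\rho(e)z=0$. By simplicity, $\rho(e)z=0$. Since $z$ commutes with $\rho(A)$ and $e$ is full, $z=0$. This proves the claim.

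By the $\ep$-test, it suffices to satisfy (\ref{Eq_SI}) approximately for finitely many $x$, including $x=1$, and finitely many pairs $(\rho,y)$. Choose a pure state $\psi$ on $A_0$. Choose $d_i$ and $c_{i,k}$ as in Lemma~\ref{L_MS}, giving a good approximation on the given elements $x$. Let $\eta>0$ be small relative to these data.

Excise $\psi$ as in \cite{AAP}. Then apply Theorem~\ref{T_Iz} finitely many times, passing to a smaller hereditary subalgebra each time. We obtain positive contractions $a,b\in A_0$, with $b\ne0$ and $ab=b$, such that
\[
\bigl\|a\bigl(d_i^*xd_j-\psi(d_i^*xd_j)\bigr)a\bigr\|<\eta
\qquad\text{and}\qquad
\|a\,d_i^*y\rho(d_j)\,\rho(a)\|<\eta
\]
for all $i,j$ and all the given $x$ and $(\rho,y)$.

Set $f_0=(f-1+\eta)_+$. Suppose $T(A_0)\ne\varnothing$. Then $\inf_\tau\tau(f_0)>0$. Since $b$ is full in $A_0$ and $f_0$ is central, also $\inf_\tau\tau(bf_0)>0$. On the other hand, $d_\tau(h)=0$ for all $\tau$. The ultrapower $(A_0)_\omega$ has strict comparison with respect to limit traces (\cite{Ro} and \cite[Lemma 1.23]{BBSTWW}). So $1_{2n}\otimes h\precsim bf_0$. If $T(A_0)=\varnothing$, the same relation holds because $A_0$ is purely infinite and simple.

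In either case there are $t_{\mu,k}\in\ov{bf_0(A_0)_\omega}$, for $\mu\in\{1,2\}$ and $k\in[n]$, such that
\[
t_{\mu,k}^*t_{\nu,l}=\delta_{\mu\nu}\delta_{kl}(h-\eta)_+.
\]
They satisfy $at_{\mu,k}=t_{\mu,k}$ and $\|ft_{\mu,k}-t_{\mu,k}\|\le\eta$. Define
\[
s_\mu=\sum_{i,k}d_it_{\mu,k}c_{i,k}.
\]
Up to errors which tend to zero with $\eta$, we have $fs_\mu=s_\mu$, $s_\mu^*y\rho(s_\nu)=0$, and
\[
s_\mu^*xs_\nu=\delta_{\mu\nu}h\sum_{i,j,k}\psi(d_i^*xd_j)c_{i,k}^*c_{j,k}.
\]
The last expression is close to $\delta_{\mu\nu}xh$, as required.
\end{proof}

\begin{prp}\label{P_SI}
Let $(h,f)$ be admissible. There are $v_1,v_2\in F^\cD$ such that $fv_\mu=v_\mu$ and $v_\mu^*v_\nu=\delta_{\mu\nu}h$ for $\mu,\nu\in\{1,2\}$.
\end{prp}

\begin{proof}
Let $s_1,s_2$ be as in Lemma~\ref{L_Tower}. We claim that, for $\rho,\theta\in\cI$,
\begin{equation}\label{Eq_Orth}
\ph_\rho(s_\mu)^*\ph_\theta(s_\nu)=\delta_{\mu\nu}\delta_{\rho\theta}\,d(\rho)^{-2}h.
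\end{equation}
Use $\ov r_\rho z=\rho\ov\rho(z)\ov r_\rho$ with $z=\ph_\theta(s_\nu)$, and the fact that $s_\mu$ commutes with $M(A)$. With $\xi=\rho\ov\rho(\ov r_\theta)\ov r_\rho$, this gives
\[
\ph_\rho(s_\mu)^*\ph_\theta(s_\nu)=\xi^*\rho\bigl(s_\mu^*\,\ov\rho\theta(s_\nu)\bigr)\xi.
\]
Decompose $\ov\rho\theta$ into irreducibles. By Lemma~\ref{L_Tower}, only the summand $\id$ contributes. So
\[
s_\mu^*\,\ov\rho\theta(s_\nu)=\delta_{\mu\nu}\delta_{\rho\theta}\,h\,r_\rho r_\rho^*.
\]
When $\theta=\rho$, the conjugate equations give $\rho(r_\rho)^*\xi=d(\rho)^{-1}\ov r_\rho$. Since $\rho(h)=h$, the claim follows.

For a nonempty finite set $\Lambda\subseteq\cI$, define
\[
v_\mu=|\Lambda|^{-1/2}\sum_{\rho\in\Lambda}d(\rho)^2\ph_\rho(s_\mu).
\]
Then $fv_\mu=v_\mu$ because $f\in F^\cD$, and $v_\mu^*v_\nu=\delta_{\mu\nu}h$ by (\ref{Eq_Orth}). For $\sigma\in\cI$, Lemma~\ref{L_Avg}(\ref{I_Fus}) and (\ref{Eq_Orth}) give
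\[
v_\mu^*\ph_\sigma(v_\mu)=\frac1{|\Lambda|}\sum_{\rho,\theta\in\Lambda}\frac{N_{\sigma\theta}^\rho d(\rho)d(\theta)}{d(\sigma)}\,h=(1-b_\sigma(\Lambda))h.
\]
Therefore
\[
\E_\sigma\bigl((\partial_\sigma v_\mu)^*\partial_\sigma v_\mu\bigr)=\ph_\sigma(h)+h-2(1-b_\sigma(\Lambda))h=2b_\sigma(\Lambda)h.
\]
By (\ref{Eq_PP}), $\|\partial_\sigma v_\mu\|^2\le2d(\sigma)^2b_\sigma(\Lambda)$. Now use Lemma~\ref{L_Folner} and the $\ep$-test.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Main}]
First suppose $T(A_0)=\varnothing$. Proposition~\ref{P_SI} gives two isometries in $F^\cD$ with orthogonal ranges. So $F^\cD$ contains a unital copy of $\mathcal O_\infty$, and hence of $\cZ$.

Now suppose $T(A_0)\ne\varnothing$. By Proposition~\ref{P_M2}, there is a unital homomorphism $M_2\to\ov F^\cD$. By Lemma~\ref{L_Avg}(\ref{I_Lift}) and projectivity of the cone over $M_2$, it lifts to a completely positive contractive order zero map $\phi\colon M_2\to F^\cD$. The pair $(1-\phi(1),\phi(e_{11}))$ is admissible. Proposition~\ref{P_SI} therefore gives $v\in F^\cD$ such that
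\[
v^*v=1-\phi(1)\qquad\text{and}\qquad\phi(e_{11})v=v.
\]
By \cite[Proposition 5.1]{RW}, these relations yield a unital homomorphism from the dimension drop algebra $Z_{2,3}$ to $F^\cD$.

Successive copies of its range commute, and they lie in $F^\cD$ by Lemma~\ref{L_Copy}(\ref{I_Cp2}). So we get a unital homomorphism from the infinite tensor power of $Z_{2,3}$ to $F^\cD$. This tensor power contains a unital copy of $\cZ$, by \cite[Theorem 1.1]{DT}.

In both cases we have a unital homomorphism $\cZ\to F^\cD$. The criterion of \cite{EGJ} recalled in Section~\ref{S_Pre} completes the proof.
\end{proof}

\section{Crossed Products by Compact Groups}\label{S_Cpt}

In this section, we derive Theorem~\ref{T_Cpt} from a statement about inclusions.

\begin{cor}\label{C_Incl}
Let $A_0$ and $\cC$ be as in Theorem~\ref{T_Main}, with an action of $\cC$ on $A_0$. Let $M$ be a separable C*-algebra which contains $A_0$ unitally. Suppose that $M$ is the closed linear span of the ranges of bounded $A_0$-bimodule maps from the correspondences of the action to $M$. Then there is a unital homomorphism $\cZ\to(A_0)_\omega\cap M'$. In particular, every C*-algebra between $A_0$ and $M$ is $\cZ$-stable.
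\end{cor}

\begin{proof}
A bounded central sequence satisfying (\ref{Eq_Inv}) asymptotically commutes with the range of every such bimodule map, and hence with $M$. So the first statement follows from Theorem~\ref{T_Main}. The second follows from the first and the central sequence criterion for $\cZ$-stability \cite[Theorem 2.2]{TW}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Cpt}]
The crossed product is simple, separable, and nuclear. So (1) implies (2) by \cite[Theorem B]{EHSSTW}, and (2) implies (1) by \cite{Ro}. Cocycle conjugate actions have isomorphic crossed products, so (3) implies (2).

Assume (2). The fixed point algebra $A_0=M^G$ is a corner of the crossed product, and this corner is full by simplicity. So $A_0$ is simple, separable, unital, nuclear, and $\cZ$-stable. Fullness of the corner also says that $\alpha$ is saturated. For a saturated action, the spectral correspondences
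\[
X_\pi=(M\otimes V_\pi)^G,
\]
indexed by the finite dimensional unitary representations $(\pi,V_\pi)$ of $G$, form a unitary tensor functor on $\operatorname{Rep}(G)$; see \cite{DCY} and \cite{Ne}. This category has countably many irreducible objects, and it is amenable \cite[Section 2.7]{NT}.

Each linear functional on $V_\pi$ induces a bounded bimodule map $X_\pi\to M$. By the Peter-Weyl theorem, the ranges of these maps span a dense subspace of $M$. Corollary~\ref{C_Incl} therefore gives a unital homomorphism $\cZ\to(M^G)_\omega\cap M'$. The elements of its range are represented by sequences which are exactly $G$-invariant. Szab\'o's absorption theorem \cite[Theorem 3.7]{Sz1} now shows that $\alpha$ is cocycle conjugate to $\alpha\otimes\id_\cZ$. This is (3).

For a closed subgroup $H$, the algebra $M^H$ lies between $M^G$ and $M$, so it is $\cZ$-stable by Corollary~\ref{C_Incl}. This includes $M$ itself. Restricting the cocycle conjugacy to $H$ shows that $C^*(H,M,\alpha|_H)$ is $\cZ$-stable.
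\end{proof}

\section{Examples}\label{S_Ex}

We describe some situations to which the theorems apply, and then two which show the need for their hypotheses. In the first two examples, $A_0$ is simple, separable, unital, nuclear, and $\cZ$-stable.

\begin{exa}
Every unitary fusion category is amenable. So is the category of vector spaces graded by a countable amenable group, with any $3$-cocycle as associator. By Theorem~\ref{T_Main}, all fusion category actions on $A_0$, and all anomalous actions of countable amenable groups on $A_0$, are equivariantly $\cZ$-stable. Taking the trivial $3$-cocycle recovers the main theorem of \cite{OA1}.
\end{exa}

\begin{exa}
Let $A_0\subseteq M$ be a unital inclusion with a conditional expectation of finite Watatani index. Suppose that the tensor category generated by the $A_0$-bimodule $M$ is amenable. This holds in finite depth, and more generally when the fusion rules have subexponential growth. By Corollary~\ref{C_Incl}, a single central copy of $\cZ$ in $(A_0)_\omega$ commutes with all of $M$, and every intermediate C*-algebra is $\cZ$-stable.
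\end{exa}

\begin{exa}
Let $M$ be simple, separable, unital, nuclear, stably finite, and $\cZ$-stable. Let $\alpha$ be an action of a second countable compact group on $M$ which has the restricted tracial Rokhlin property with comparison. The crossed product is then simple and $\cZ$-stable \cite{MP}; for pureness without nuclearity, see \cite[Section 6]{ABMPS}. Theorem~\ref{T_Cpt} shows that the action itself absorbs $\id_\cZ$. Consequently the crossed products by all closed subgroups are $\cZ$-stable, and we do not need to know whether the restricted actions have any Rokhlin property.
\end{exa}

\begin{exa}\label{E_Sharp}
Let the circle act on $M=\bigotimes_{n=1}^\infty M_2$ by $\bigotimes_n\operatorname{Ad}(\operatorname{diag}(1,\zeta))$. The product of the vector states given by the first basis vector restricts to a character on the fixed point algebra. So the fixed point algebra is not $\cZ$-stable, and neither is the crossed product, of which it is a corner. Thus an action of a compact group on a UHF algebra need not be equivariantly $\cZ$-stable.

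Amenability cannot be omitted from Theorem~\ref{T_Main}, even for groups. For every nonamenable countable group $G$, the Bernoulli shift on $\bigotimes_G\cZ\cong\cZ$ fails to be equivariantly $\cZ$-stable \cite{GL}.
\end{exa}

\end{document}
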